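# Strong Asymptotics and Universality for Matrix-Valued Orthogonal Polynomials with Non-Commutative Varying Weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the orthogonal polynomials of degree $n$ for an $N\times N$ weight $\mathrm e^{-nQ/2}M\mathrm e^{-nQ^*/2}$ on the real line. Their asymptotics have been obtained for scalar $Q$, and for one family of $2\times2$ potentials with a spectral curve of genus zero. Here we prove strong asymptotics for a class containing every Hermitian matrix polynomial $Q$ of even degree with positive definite leading coefficient, as well as semiclassical weights of Laguerre type. The size, the genus and the number of cuts are arbitrary, singular equilibrium measures are allowed, and $M$ need not commute with $Q$. We also compute the limits of the Christoffel–Darboux kernel in the bulk and at regular edges. For Laguerre-type weights the bulk limit can be a non-commutative kernel which is not a sum of sine kernels.

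## 1 Introduction

The role of orthogonal polynomials in random matrix theory rests on their large degree behaviour for varying weights $\mathrm e^{-nq(x)}$. For real analytic $q$ this behaviour was determined by Deift, Kriecherbauer, McLaughlin, Venakides and Zhou [11]. An equilibrium measure gives the exponential growth, a problem on the plane slit along its support gives the amplitude, and the Christoffel–Darboux kernel has the sine and Airy kernels as local limits.

For *matrix-valued* orthogonal polynomials, the finite $n$ part of the theory is well developed. Cafasso and de la Iglesia related Hermite-type weights to a non-commutative Painlevé IV equation [5], and the weights $x^\alpha\mathrm e^{-x-s/x}x^Bx^{B^*}$ to non-commutative Toda and Painlevé III systems [6]. They observed in [5] that, in their examples, the non-commutativity disappears in the scaling limit. This leaves two questions: what replaces [11] when the potential is a matrix, and can the limits be non-commutative?

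Only special cases of the first question seem to have been treated. Deaño and Román [9] and Lahiry [16] considered $\mathrm e^{-nq(x)}M(x)$ with *scalar* $q$, with one and several cuts respectively. The closest work is by Alves [1], who treats $2\times2$ weights $\mathrm e^{-nQ}M$ where $Q$ and $M$ commute with a given matrix polynomial of degree one. There the spectral curve has genus zero, and the equilibrium measure is assumed to be regular and supported on one interval. The passage from matrix orthogonality to scalar orthogonality on a spectral curve was developed by Charlier [7], Groot and Kuijlaars [14] and Bertola [4], with tiling models as a main motivation.

Our goal is to answer both questions. Theorem 4.1 gives strong asymptotics in any size and genus, with no regularity assumption on the equilibrium measure. Theorems 4.3 and 4.4 give the bulk and edge limits. Over a real point, each sheet of the spectral curve carries an interval of admissible frequencies, which we call its window. Each frequency thus selects a set of eigenvectors of $Q$, and the orthogonal projections onto the spans of these sets control both the amplitude of the polynomials and the bulk kernel. For Hermitian $Q$ the windows are nested and the projections commute. For the weights of [6] they need not commute, and a different bulk limit appears (Proposition 5.3).

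We do not use Riemann–Hilbert problems. The comparison with an extremal problem in a Hardy space is the method of Widom [22], applied to scalar varying weights by Totik [21]. The use of normal families and Paley–Wiener spaces follows Lubinsky [18]. Our trial functions are corrected by a $\bar\partial$ problem, as in McLaughlin and Miller [19], and we solve it by Hörmander's estimate in the equilibrium metric, as in Berman [2]. The price is that our errors are $o(1)$, whereas [1] obtains the rate $O(1/n)$ in its setting. We do not compute the local kernels at critical points, and we exclude potentials that fail to be diagonalizable somewhere on the interval.

Section 2 introduces the weights, the equilibrium problem and the windows. Section 3 constructs the model space and compares it with the space of polynomials. The main theorems are stated and proved in Section 4, and Section 5 specializes them to Hermitian potentials and to Laguerre-type weights.

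## 2 From the weight matrix to the spectral curve

Let $\mathcal I\subset\mathbb R$ be an open interval, and consider
$$W_n(x)=T_n(x)T_n(x)^*,\qquad T_n(x)=\mathrm e^{-nQ(x)/2}M(x)^{1/2},\qquad x\in\mathcal I,$$
where $M$ is continuous and positive definite. The monic orthogonal polynomials are defined by
$$\int_{\mathcal I}P_{k,n}W_nP_{l,n}^*\,dx=h_{k,n}\delta_{kl},$$
and we write $P_n=P_{n,n}$, $h_n=h_{n,n}$. Let $\mathcal P_n$ be the space of row polynomials of degree at most $n$, with norm $\|p\|=\|pT_n\|_{L^2(\mathcal I)}$. Constants $C,c>0$ never depend on $n$.

Let $X$ be a compact Riemann surface, possibly disconnected. Let $z$ be a meromorphic function on $X$ of total degree $N$, non-constant on each component, and let $v$ be a column of $N$ meromorphic functions on $X$. A point of the Riemann sphere is *regular* if it has $N$ distinct preimages and the values of $v$ there form an invertible matrix $V=(v_1,\dots,v_N)$. We make two assumptions.

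- **(H1)** Every point of $\mathcal I\cup\{\infty\}$ is regular, and on $\mathcal I$ we have $Q=V\operatorname{diag}(q_1,\dots,q_N)V^{-1}$, where the $q_j$ are complex-valued real analytic functions.
- **(H2)** There is $n_0$ such that, for each $c>0$, outside a compact subset of $\mathcal I$ we have $\|W_n(x)\|\le(2+|x|)^{-cn}$ for all $n\ge n_0$.

Thus the eigenvectors of $Q$ are algebraic, while its eigenvalues need not be. Examples are given in Section 5. The finitely many fibres over non-regular points are called *exceptional*. Degree $n+k$, with $k$ fixed, is covered by replacing $M$ with $\mathrm e^{kQ/2}M\mathrm e^{kQ^*/2}$.

The set $\Gamma=z^{-1}(\mathcal I)$ consists of $N$ arcs, the sheets, and $q$ denotes the function equal to $q_j$ on the $j$th one. The functions $v_j,q_j$ are continued to a complex neighbourhood of $\mathcal I$. If $\mathbf e_j(x)$ is the $j$th row of $V^{-1}M^{1/2}$, then
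$$pT_n=\sum_j y_j\,\mathbf e_j,\qquad y_j=p\,v_j\,\mathrm e^{-nq_j/2}.\tag{2.1}$$

Let $u$ be the upper envelope of the subharmonic functions on $X\setminus z^{-1}(\infty)$ that are at most $\log^+|z|+O(1)$ everywhere and at most $\operatorname{Re}q/2$ on $\Gamma$. Letting $n\to\infty$ in (H2) gives $\operatorname{Re}q_j\ge c\log(2+|x|)$ outside a compact set, for every $c$. Hence it suffices to impose the constraint on a large compact union of arcs. Standard weighted potential theory ([20, Chapter I] for the sphere, [3, Section 1] in general) then gives the following facts.

- The function $u$ is subharmonic and continuous, arcs being non-thin at each of their points.
- The function $u-\log|z|$ is harmonic near the points $\infty_1,\dots,\infty_N$ over $\infty$. We denote its values there by $\kappa_1,\dots,\kappa_N$.
- The *equilibrium measure* $\mu=\Delta u/2\pi$ has compact support $S\subset\Gamma$, and $u=\operatorname{Re}q/2$ on $S$.

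The mass of $\mu$ on a component of $X$ is the degree of $z$ on that component, but the mass of an individual sheet is not prescribed. Let $S_j\subset\mathcal I$ be the projection of the part of $S$ on the $j$th sheet, and let $\Sigma=\bigcup_jS_j$. Near $\mathcal I$ put
$$\varphi_j=u|_{\text{sheet }j}-\tfrac12\operatorname{Re}q_j .$$
Then $\varphi_j\le0$ on $\mathcal I$ and $\varphi_j=0$ on $S_j$. The next statement is a local form of results of Lewy [17] and of Deift, Kriecherbauer and McLaughlin [10].

**Proposition 2.1.** *There are functions $\eta_j$ and $R_j\not\equiv0$, holomorphic near $\mathcal I$ and real on $\mathcal I$, such that*
$$\varphi_j=-\operatorname{Im}\eta_j+\psi_j,\qquad\psi_j(\bar z)=\psi_j(z),\qquad(2\partial_z\psi_j)^2=R_j .$$
*On the $j$th sheet $\mu$ has density $\rho_j=\pi^{-1}\sqrt{\max(-R_j,0)}$, and $S_j$ is a finite union of intervals. The zeros of $\varphi_j$ in $\mathcal I\setminus S_j$ are zeros of $R_j$. The gradient of $\varphi_j$ is continuous up to $\mathcal I$ from either side, so $u$ is locally Lipschitz.*

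*Proof.* The Laplacian of $\varphi_j$ is carried by $\mathbb R$. Hence the odd part of $\varphi_j$ under $z\mapsto\bar z$ is harmonic, and it has the form $-\operatorname{Im}\eta_j$.

The even part $\psi_j$ is non-positive on $\mathcal I$, so the maximum principle in half-discs gives $\psi_j\le C|\operatorname{Im}z|$ locally. For $x\in S_j$ we have $\psi_j(x)=0$, and Jensen's formula gives $\int_0^r\mu([x-t,x+t])\,dt/t\le Cr$ on this sheet. Therefore $\mu$ has a bounded density $\rho_j$.

It follows that $2\partial_z\psi_j$ is locally of class $H^2$ above $\mathcal I$, with boundary values $\varphi_j'-i\pi\rho_j$. Almost everywhere, either $\varphi_j'=0$ (on $S_j$) or $\rho_j=0$ (off $S_j$). The square $R_j$ is thus locally of class $H^1$ with real boundary values $(\varphi_j')^2-\pi^2\rho_j^2$, and it continues across $\mathcal I$ by reflection. If $R_j\equiv0$, then $\varphi_j$ is constant on $\mathcal I$, contrary to the growth of $\operatorname{Re}q_j$. The other assertions follow, since a zero of $\varphi_j$ in $\mathcal I\setminus S_j$ is a maximum on $\mathcal I$. ∎

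We define the *frequencies* and the *window* of the $j$th sheet by
$$\xi_j^\pm(x)=\eta_j'(x)\mp\pi\rho_j(x),\qquad J_j(x)=\big(\xi_j^+(x),\xi_j^-(x)\big).$$
The window is open, and it is empty when $\rho_j(x)=0$. Locally uniformly in $x$,
$$\varphi_j(x+it)=\varphi_j(x)-\xi_j^\pm(x)\,t+o(t),\qquad\pm t\downarrow0.\tag{2.2}$$
The main object of the paper is the matrix
$$\Pi(x,\xi)=\text{orthogonal projection onto }\operatorname{span}\{\mathbf e_j(x):\ \xi\in J_j(x)\}.\tag{2.3}$$

## 3 The model Hardy space and some approximation lemmas

Regard $\Omega=X\setminus S$ as the interior of a compact bordered surface $\overline\Omega$. The two sides of each slit are distinguished, and the local coordinate at a tip $x$ is $\sqrt{z-x}$. Every component of $\overline\Omega$ has non-empty boundary.

Let $\mathcal H_n$ be the space of rows $P$, holomorphic on $\mathbb C\setminus\Sigma$ and $O(z^n)$ at infinity, such that $Pv$ continues holomorphically across $\Gamma\setminus S$ and belongs to the Smirnov class $E^2$ near $S$. Denote by $y_{j,\pm}$ the boundary values of $Pv_j\mathrm e^{-nq_j/2}$ from above and below. Put
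$$Y^\xi(x)=\Big(\sum_{\xi_j^\pm(x)=\xi}y_{j,\pm}(x)\,\mathbf e_j(x)\Big)\big(I_N-\Pi(x,\xi)\big),$$
where the sum runs over the pairs $(j,\pm)$ with $\rho_j(x)>0$. For each $x$ at most $2N$ values of $\xi$ contribute. We set
$$\|P\|_*^2=\int_\Sigma\sum_\xi|Y^\xi|^2dx,\qquad\mathcal TP=\sum_\xi Y^\xi,\tag{3.1}$$
with $\mathcal TP=0$ off $\Sigma$. Since the $\mathbf e_j$ form a basis, $\|P\|_*^2$ is comparable, uniformly in $n$, to $\sum_j\int_{S_j}(|y_{j,+}|^2+|y_{j,-}|^2)\,dx$.

We first show that $\mathcal H_n$ depends on $n$ only through parameters in a compact set. Let $g$ be the multivalued holomorphic function with $\operatorname{Re}g=u$. An open Riemann surface containing $\overline\Omega$ carries holomorphic differentials with arbitrary periods. Hence there are linear combinations $\sigma_n$ of finitely many fixed primitives, with bounded coefficients and imaginary periods, such that
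$$E_n=\exp(ng-\sigma_n)$$
is single-valued on $\Omega$. It has poles of order $n$ at the $\infty_j$, no other zeros or poles, and $|E_n|\asymp\mathrm e^{nu}$.

Choose an effective divisor $D$ on the exceptional fibres, so large that two properties hold near these fibres. Every $Pv$ with $P$ holomorphic has divisor at least $-D$. Every function with divisor at least $D$ is of this form. The second property can be arranged because $P$ is recovered from $f=Pv$ as $(f_1,\dots,f_N)V^{-1}$, where $f_j$ is the value on the $j$th sheet.

Let $\mathcal E$ be the Hilbert space of meromorphic functions on $\Omega$ with divisor at least $-D$ and of class $E^2$ near $S$, normed by their boundary values in $L^2(dx)$. The *jet* of $F\in\mathcal E$ is its class in the finite-dimensional space $\mathcal O(D)/\mathcal O(-D)$. The map $P\mapsto F=Pv/E_n$ identifies $\mathcal H_n$ with
$$\{F\in\mathcal E:\ \operatorname{jet}F\in\mathcal L_n\},$$
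where $\mathcal L_n$ is a subspace whose dimension is independent of $n$.

For $p\in\mathcal P_n$, formula (2.1) gives $\|pv/E_n\|_{\mathcal E}\le C\|p\|$. By Cauchy's formula, near any compact subset of $\mathcal I$,
$$|y_j(z)|\le C\|p\|\min\big(1,\operatorname{dist}(z,S_j)\big)^{-1/2}\,\mathrm e^{n\varphi_j(z)}.\tag{3.2}$$

Remove from $\Sigma$ the zeros of the $R_j$ and the isolated points at which two frequencies meet. These are finitely many, because on either side of any point the frequencies are holomorphic functions of the square root of the distance to it. Let $O$ be one of the remaining open intervals. On $O$, each sheet has either a non-empty window or $\varphi_j<0$, and two frequencies are either identical or nowhere equal.

For each distinct frequency $\xi(x)$ of a non-empty window on $O$, fix a primitive $\theta_\xi$. If $\xi=\xi_j^\pm$, then $E_{n,\pm}\mathrm e^{-nq_j/2}$ equals $\mathrm e^{in\theta_\xi-\sigma_n}$ times a unimodular constant. Thus
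$$Y^\xi=\mathrm e^{in\theta_\xi}A_n^\xi F,$$
where $A_n^\xi F(x)$ is linear in the boundary values of $F$ over $x$, with bounded coefficients.

Every subsequence has a further subsequence along which $\sigma_n$, the unimodular constants and $\mathcal L_n$ converge. In Propositions 3.3 and 3.4, $n$ runs along such a subsequence. Then $A_n^\xi\to A^\xi$ uniformly and $\mathcal L_n\to\mathcal L$, and we put
$$\mathcal H=\{F\in\mathcal E:\operatorname{jet}F\in\mathcal L\},\qquad\|F\|_{\mathcal H}^2=\sum_O\sum_\xi\int_O|A^\xi F|^2dx .$$
We write $p_n\rightsquigarrow F$ if $p_nv/E_n\to F$ locally uniformly on $\Omega$ minus the exceptional fibres.

Call $F\in\mathcal E$ *smooth of order $m$* if it continues holomorphically across the boundary of $\overline\Omega$ and, on each sheet $j$, vanishes to order at least $m$ at the boundary points over the zeros of $R_j$.

**Lemma 3.1.** *For each $m$, the smooth functions of order $m$ are dense in $\mathcal E$. They realize arbitrary jets together with arbitrary values at the $\infty_j$.*

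*Proof.* The second claim follows from the theorems of Weierstrass and Mittag-Leffler on an open surface containing $\overline\Omega$. It reduces the first claim to functions without poles.

Given a boundary point, let $b$ be holomorphic near $\overline\Omega$ with a single, simple zero at that point. As $\varepsilon\to0$ in a suitable direction, $b/(b-\varepsilon)$ is holomorphic and uniformly bounded on $\overline\Omega$, and it tends to $1$ away from the point. Multiplying by such factors at the tips approximates any element of $E^2$ by elements of the Hardy space $H^2(\Omega)$. In the latter space, functions holomorphic on $\overline\Omega$ are dense. Further factors of the same kind produce the required zeros. ∎

**Lemma 3.2.** *Let $\tilde f_n$ be locally bounded functions on $X$ minus the exceptional fibres and the $\infty_j$. Assume that:*

- *near these points $\tilde f_n=Pv$, with $P$ holomorphic, respectively $P=O(z^n)$;*
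- *$\bar\partial\tilde f_n$ is supported in a fixed compact set avoiding these points, and $|\bar\partial\tilde f_n|\le Cn^{-2}\mathrm e^{nu}$;*
- *$|\tilde f_n|\le C\mathrm e^{nu}$ over a large circle $|z|=r$.*

*Then, for large $n$, there are $p_n\in\mathcal P_n$ with $|p_nv-\tilde f_n|\le Cn^{-1}\mathrm e^{nu}$. Moreover $\int_{\mathcal I\setminus K}|p_nT_n|^2dx\to0$ for some compact $K\subset\mathcal I$.*

*Proof.* We use the Hörmander–Demailly theorem [12] in the following form. Suppose that a line bundle $L$ on $X$ has a possibly singular metric for which the curvature of $L\otimes K_X^{-1}$ dominates a fixed area form. Then $\bar\partial r=\beta$ has a solution with $\|r\|_{L^2}\le C\|\beta\|_{L^2}$, where $C$ does not depend on $L$.

Take $L=z^*\mathcal O(n)\otimes\mathcal O(-D)$. For a large fixed $m_0$, the bundle $z^*\mathcal O(m_0)\otimes\mathcal O(-D)\otimes K_X^{-1}$ has a smooth metric of positive curvature. On the remaining factor $z^*\mathcal O(n-m_0)$ use the semipositive metric $\mathrm e^{-2(n-m_0)u}$. Up to constants independent of $n$, the resulting pointwise norm dominates $|r|\mathrm e^{-nu}$, and is comparable to it away from $D$.

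We obtain $r_n$ with $\bar\partial r_n=\bar\partial\tilde f_n$, vanishing along $D$ and $O(z^n)$ at infinity, such that $\|r_n\mathrm e^{-nu}\|_{L^2(X)}\le Cn^{-2}$. On a coordinate disc of radius $1/n$ the function $nu$ oscillates by $O(1)$; near $\infty_j$ we work with $r_n/z^n$ and $u-\log|z|$. The Cauchy–Pompeiu formula on such discs gives $|r_n|\le Cn^{-1}\mathrm e^{nu}$.

By the choice of $D$, we have $\tilde f_n-r_n=p_nv$ with $p_n$ entire and $O(z^n)$, so $p_n\in\mathcal P_n$. The bound over the circle gives $|p_n(x)|\le C^n(2+|x|)^n$, and (H2) yields the last claim. ∎

**Proposition 3.3.** *If $p_n\in\mathcal P_n$ is bounded in norm, then along a subsequence $p_n\rightsquigarrow F\in\mathcal H$, and $\|F\|_{\mathcal H}\le\liminf\|p_n\|$.*

*Proof.* Pass to a subsequence realizing the lower limit along which $p_nv/E_n$ converges weakly in $\mathcal E$ to some $F$. Jets and point values converge, so $F\in\mathcal H$ and $p_n\rightsquigarrow F$. We may also assume that, for each $O$ and $\xi$, the rows $\mathrm e^{-in\theta_\xi}p_nT_n$ converge weakly in $L^2(O)$ to $a^\xi=\sum_ja_j^\xi\mathbf e_j$.

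If the $j$th window is non-empty and $\xi=\xi_j^\pm$, then $a_j^\xi$ is the weak limit of $\mathrm e^{-in\theta_\xi}y_j$. This is exactly the coefficient of $\mathbf e_j$ that enters $A^\xi F$ before the projection is applied.

Suppose instead that the $j$th window is empty, or that $\xi$ lies outside its closure. By (2.2),
$$\varphi_j+\operatorname{Im}\theta_\xi\le-c|\operatorname{Im}z|$$
on at least one side of any interval $[x_1,x_2]\subset O$. Deform $\int_{x_1}^{x_2}\mathrm e^{-in\theta_\xi}y_j\,dx$ to a rectangular path on that side. By (3.2) the integrand is $O(|\operatorname{Im}z|^{-1/2}\mathrm e^{-cn|\operatorname{Im}z|})$, so the integral tends to zero. Hence $a_j^\xi=0$.

The remaining indices have $\xi\in J_j$. Therefore $a^\xi(I_N-\Pi)=A^\xi F$, and $|a^\xi|\ge|A^\xi F|$. Distinct phases on $O$ have nowhere equal derivatives, so the Riemann–Lebesgue lemma gives
$$0\le\int_O\Big|p_nT_n-\sum_\xi\mathrm e^{in\theta_\xi}a^\xi\Big|^2=\int_O|p_nT_n|^2-\sum_\xi\int_O|a^\xi|^2+o(1).$$
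Summing over $O$ ends the proof. ∎

**Proposition 3.4.** *For every $F\in\mathcal H$ there are $p_n\in\mathcal P_n$ with $p_n\rightsquigarrow F$ and*
$$p_nT_n-\sum_\xi\mathrm e^{in\theta_\xi}A^\xi F\to0\quad\text{in }L^2(\mathcal I),\tag{3.3}$$
*the sum being zero off $\Sigma$. In particular $\|p_n\|\to\|F\|_{\mathcal H}$.*

*Proof.* By Lemma 3.1 and a diagonal argument, we may assume that $F$ is smooth of a large order $m$. It also suffices to obtain (3.3) up to an arbitrarily small fixed error. By the same lemma there are $F_n\to F$, in a fixed finite-dimensional space of smooth functions of order $m$, with $\operatorname{jet}F_n\in\mathcal L_n$. We modify $F_nE_n$ in two steps.

*Removing the jump.* Let $(x_1,x_2)\subset S_j$ be an interval between consecutive zeros of $R_j$. Let $f^+$ and $f^-$ be the continuations of $F_nE_n$ across it, from above and from below. Put
$$\delta(x)=\varepsilon(x-x_1)(x_2-x),\qquad\chi(z)=\chi_0\big(\operatorname{Im}z/\delta(\operatorname{Re}z)\big),$$
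where $\varepsilon$ is small and $\chi_0\in C_c^\infty(-1,1)$ equals $1$ near $0$. In the lens $|\operatorname{Im}z|<\delta$, replace $F_nE_n$ by $f^++\chi f^-$ above the interval and by $f^-+\chi f^+$ below it. The result equals $f^++f^-$ near the interval, so it has no jump.

Harmonic continuation across the interval changes $\psi_j$ into $-\psi_j$. Hence the added term is $O(\delta^{m/2}\mathrm e^{nu-2n\psi_j})$. In the upper half of the lens the vertical derivative of $\psi_j$ is $\operatorname{Re}\sqrt{-R_j}$, which is at least $c\,\delta^{l}$ for some $l$ depending only on $R_j$. On the support of $\bar\partial\chi$ we have $|\operatorname{Im}z|\asymp\delta$ and $|\bar\partial\chi|\le C/\delta$. The $\bar\partial$ derivative of the new function is therefore bounded by
$$C\delta^{m/2-1}\mathrm e^{-cn\delta^{l+1}}\mathrm e^{nu}\le Cn^{-2}\mathrm e^{nu}$$
if $m$ is large. The function is bounded near $x_1$ and $x_2$, so these points contribute nothing to the distributional derivative.

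*Adding the interior frequencies.* Fix $O$, $\xi$ and $j$ with $\xi\in J_j$ on $O$. Approximate in $L^2(O)$ the coefficient of $\mathbf e_j$ in $A^\xi F$ by a function $a\in C_c^\infty(O)$. Extend $a$ to a thin neighbourhood of its support, with compact support and with $\bar\partial a=O(|\operatorname{Im}z|^2)$. On the $j$th sheet add
$$a(z)\,\mathrm e^{in\theta_\xi(z)+nq_j(z)/2}.$$
Since $\xi\in J_j$, formula (2.2) shows that the exponential is at most $\mathrm e^{nu-cn|\operatorname{Im}z|}$ on both sides. This term also has $\bar\partial$ derivative $O(n^{-2}\mathrm e^{nu})$.

Call the resulting function $\tilde f_n$. Then $\tilde f_n/E_n\to F$ locally uniformly off $S$ and the exceptional fibres. On $S_j$, the function $\tilde f_n\mathrm e^{-nq_j/2}$ is the coefficient of $\mathbf e_j$ in $\sum_\xi\mathrm e^{in\theta_\xi}A^\xi F$, up to the chosen error and $o(1)$. On $K\setminus S_j$, for $K\subset\mathcal I$ compact, it is $O(\mathrm e^{n\varphi_j})$, which tends to zero boundedly almost everywhere. Lemma 3.2 now gives $p_n$ satisfying (3.3). The convergence of the norms follows from the Riemann–Lebesgue lemma. ∎

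The following elementary lemma turns such pairs of statements into convergence of reproducing kernels.

**Lemma 3.5.** *Let $H$ be a Hilbert space. Suppose given a notion of convergence of sequences $p_n\in\mathcal P_n$ to elements $F\in H$ such that:*

1. *every bounded sequence has a subsequence converging to some $F$ with $\|F\|\le\liminf\|p_n\|$;*
2. *every $F$ in a dense subset of $H$ is the limit of a sequence with $\|p_n\|\to\|F\|$.*

*Let $\ell_n$ and $\ell$ be bounded functionals such that $\ell_n(p_n)\to\ell(F)$ along every bounded subsequence converging to $F$. Then $\|\ell_n\|\to\|\ell\|$. For two such families, the inner products of the Riesz representatives converge.*

*Proof.* Applying 1 to unit vectors at which $\ell_n$ attains its norm gives $\limsup\|\ell_n\|\le\|\ell\|$. Property 2 gives $\liminf\|\ell_n\|\ge\|\ell\|$. The last claim follows by polarization. ∎

## 4 The strong asymptotics and the universality limits

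Let $\widehat P_n=z^nI_N+O(z^{n-1})$ be the matrix whose rows belong to $\mathcal H_n$ and have the least possible norm (3.1). Let $\widehat h_n$ be the Gram matrix of its rows.

**Theorem 4.1.** *Assume* (H1) *and* (H2). *As $n\to\infty$:*

(a) $\widehat h_n^{-1/2}h_n\widehat h_n^{-1/2}\to I_N$;

(b) $\mathrm e^{-nu}\,\widehat h_n^{-1/2}(P_n-\widehat P_n)v\to0$ *locally uniformly on $\Omega$ minus the exceptional fibres;*

(c) $\widehat h_n^{-1/2}\big(P_nT_n-\mathcal T\widehat P_n\big)\to0$ *in $L^2(\mathcal I)$.*

*The main term $\mathrm e^{-nu}\widehat h_n^{-1/2}\widehat P_nv$ in* (b) *is locally bounded, and along no subsequence does it tend to zero on an open set.*

*Proof.* It suffices to argue along a subsequence as in Section 3. Let $k_{n,j}\in\mathcal P_n$, $\widehat k_{n,j}\in\mathcal H_n$ and $k_j\in\mathcal H$ be the Riesz representatives of the functional $F\mapsto F(\infty_j)$, where $F=Pv/E_n$ in the first two spaces. Let $G_n$, $\widehat G_n$ and $G$ be the corresponding Gram matrices. By Lemma 3.1, $G$ is positive definite.

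The norms and the subspaces defining $\mathcal H_n$ converge to those defining $\mathcal H$. Hence $\widehat k_{n,j}v/E_n\to k_j$ in $\mathcal E$, and $\widehat G_n\to G$.

Propositions 3.3 and 3.4 verify the hypotheses of Lemma 3.5, so $G_n\to G$ as well. If $p_n$ is the sequence given by Proposition 3.4 for $F=k_j$, then
$$\|k_{n,j}-p_n\|^2=\|k_{n,j}\|^2-2\operatorname{Re}\,(p_nv/E_n)(\infty_j)+\|p_n\|^2\to0 .$$
Consequently $k_{n,j}\rightsquigarrow k_j$, and by (3.3) we have $k_{n,j}T_n-\mathcal T\widehat k_{n,j}\to0$ in $L^2(\mathcal I)$.

Write $E_n\sim\epsilon_{n,j}z^n$ at $\infty_j$, so that $|\epsilon_{n,j}|\asymp\mathrm e^{n\kappa_j}$, and put
$$\Lambda_n=V(\infty)\operatorname{diag}(\epsilon_{n,j})^{-1}.$$
The row of values of $Pv/E_n$ at the $\infty_j$ is the coefficient of $z^n$ in $P$ multiplied by $\Lambda_n$. The $k_{n,j}$ span the orthogonal complement of the polynomials of degree less than $n$, and likewise for the $\widehat k_{n,j}$ in $\mathcal H_n$. If $k_n$ and $\widehat k_n$ are the matrices with these rows, then
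$$P_n=\Lambda_nG_n^{-1}k_n,\quad h_n=\Lambda_nG_n^{-1}\Lambda_n^*,\quad\widehat P_n=\Lambda_n\widehat G_n^{-1}\widehat k_n,\quad\widehat h_n=\Lambda_n\widehat G_n^{-1}\Lambda_n^*.\tag{4.1}$$
In particular $\widehat h_n^{-1/2}\Lambda_n$ and its inverse are bounded, and (a)–(c) follow.

Finally, $\Lambda_n^{-1}\widehat P_nv/E_n$ converges to a meromorphic column which equals the $j$th unit vector at $\infty_j$. Every component of $\Omega$ contains some $\infty_j$, which proves the last assertion. ∎

**Corollary 4.2.** *We have $\log\det h_n=-2n\sum_j\kappa_j+O(1)$. The normalized counting measure of the zeros of $\det P_n$ converges weakly to $N^{-1}\sum_j\rho_j(x)\,dx$.*

*Proof.* The first claim follows from (4.1). Near infinity, the matrices with columns $\Lambda_n^{-1}P_nv_j/E_n$ are holomorphic, uniformly bounded, and equal to $I_N$ at $\infty$. Hence $\det P_n$ has no zeros outside a fixed disc, and for large $|z|$
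$$\frac1n\log|\det P_n(z)|\to\sum_j\big(u|_{\text{sheet }j}-\kappa_j\big)=\int\log|z-x|\sum_j\rho_j(x)\,dx .$$
The zeros are real [8], so this determines their limit distribution. ∎

**Remark.** Suppose that no two frequencies of non-empty windows coincide on an interval. Then the norm (3.1) is scalar:
$$\|P\|_*^2=\sum_{j,\pm}\int_{S_j}|y_{j,\pm}|^2w_j^\pm\,dx,\qquad w_j^\pm(x)=\big|\mathbf e_j(x)\big(I_N-\Pi(x,\xi_j^\pm(x))\big)\big|^2.\tag{4.2}$$
Each $w_j^\pm$ is a Schur complement of the Gram matrix of the $\mathbf e_k$, and it may jump where two frequencies cross. If the jet conditions only prescribe a divisor, $\widehat P_n$ is given by the Szegő kernel of a line bundle on $\overline\Omega$, for which see [13, Chapter VI]. At the other extreme, for scalar $Q$ all the windows coincide, and (3.1) is the extremal problem for the matrix Szegő function.

We now turn to the Christoffel–Darboux kernel
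$$K_n(x,x')=T_n(x)^*\sum_{k=0}^nP_{k,n}(x)^*h_{k,n}^{-1}P_{k,n}(x')\,T_n(x').$$

**Theorem 4.3.** *Assume* (H1) *and* (H2). *For every $x_0\in\mathcal I$, locally uniformly in $\zeta,\zeta'\in\mathbb R$,*
$$\frac1nK_n\Big(x_0+\frac\zeta n,\,x_0+\frac{\zeta'}n\Big)\to K(\zeta,\zeta')=\frac1{2\pi}\int_{\mathbb R}\mathrm e^{i\xi(\zeta'-\zeta)}\,\Pi(x_0,\xi)\,d\xi.\tag{4.3}$$

*Proof.* Let $H\subset L^2(\mathbb R,\mathbb C^N)$ consist of the rows $\sum_jY_j\mathbf e_j(x_0)$, where $Y_j(\zeta)=\int_{J_j(x_0)}a_j(\xi)\mathrm e^{i\xi\zeta}d\xi$ with $a_j\in L^2$. By Plancherel's theorem its reproducing kernel is $K$. Say that $p_n$ converges to this row if, for each $j$,
$$Y_{n,j}(\zeta)=n^{-1/2}y_j(x_0+\zeta/n)\to Y_j(\zeta)$$
locally uniformly in $\mathbb C$. We check the two hypotheses of Lemma 3.5.

If $\|p_n\|$ is bounded, then (3.2) and (2.2) give, for $\zeta$ in a compact set and $\pm\operatorname{Im}\zeta>0$,
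$$|Y_{n,j}(\zeta)|\le C|\operatorname{Im}\zeta|^{-1/2}\,\mathrm e^{-\xi_j^\pm(x_0)\operatorname{Im}\zeta+o(1)},$$
with $C$ independent of the compact set. The majorant is locally integrable, so the mean value property shows that the $Y_{n,j}$ form a normal family. A limit $Y_j$ is entire and obeys the same bound. Fatou's lemma gives $\|\sum_jY_j\mathbf e_j(x_0)\|\le\liminf\|p_n\|$. By the Paley–Wiener theorem the spectrum of $Y_j$ lies in $[\xi_j^+(x_0),\xi_j^-(x_0)]$; in particular $Y_j=0$ if the window is empty. This is hypothesis 1.

For hypothesis 2, take $a_j\in C_c^\infty(J_j(x_0))$. Let $\chi$ be a smooth cutoff supported in a small disc about $x_0$ and equal to $1$ near $x_0$. On the $j$th sheet put
$$\tilde f_n=n^{1/2}\chi(z)\,Y_j\big(n(z-x_0)\big)\,\mathrm e^{nq_j/2}.$$
By integration by parts and (2.2), for every $m$ we have in this disc
$$|Y_j(n(z-x_0))|\le C_m(1+n|z-x_0|)^{-m}\mathrm e^{n\varphi_j(z)} .$$
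So Lemma 3.2 applies. The polynomials it provides converge to the given row, and their norms converge by the continuity of the $\mathbf e_j$.

Apply Lemma 3.5 to the entries of $n^{-1/2}(pT_n)(x_0+\zeta_n/n)$, for arbitrary convergent real sequences $\zeta_n$. This gives (4.3) locally uniformly. ∎

For the edge, expand the kernel in the frame (2.1):
$$K_n(x,x')=\sum_{j,k}L_n^{jk}(x,x')\,\mathbf e_j(x)^*\mathbf e_k(x').$$
We state the result for right endpoints; left endpoints follow by reflection.

**Theorem 4.4.** *Let $x_0$ be a right endpoint of an interval of $S_j$ at which $R_j$ has a simple zero, and let $\xi_0=\eta_j'(x_0)$. Assume that no $k\ne j$ satisfies both $\varphi_k(x_0)=0$ and $\xi_0\in\{\xi_k^+(x_0),\xi_k^-(x_0)\}$. Put*
$$\gamma=R_j'(x_0)^{1/3},\qquad w=\big|\mathbf e_j(x_0)(I_N-\Pi(x_0,\xi_0))\big|^2 .$$
*Then, for $x=x_0+\zeta/(\gamma n^{2/3})$ and $x'=x_0+\zeta'/(\gamma n^{2/3})$, locally uniformly in real $\zeta,\zeta'$,*
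$$\frac{\mathrm e^{in(\eta_j(x)-\eta_j(x'))}}{\gamma n^{2/3}}\,L_n^{jj}(x,x')\to\frac1w\int_0^\infty\operatorname{Ai}(\zeta+t)\operatorname{Ai}(\zeta'+t)\,dt .$$

*Proof.* Near $x_0$ we have $\psi_j=-\frac23\operatorname{Re}\lambda^{3/2}$, where $\lambda$ is conformal, real on $\mathbb R$, with $\lambda(x_0)=0$ and $\lambda'(x_0)=\gamma$. In the variable $\zeta=n^{2/3}\lambda(z)$ put
$$Y_{n,k}(\zeta)=(\gamma n^{2/3})^{-1/2}\,\mathrm e^{-in\eta_j}y_k .$$
The transform $a\mapsto\mathcal Aa(\zeta)=\int a(t)\operatorname{Ai}(\zeta+t)\,dt$ is unitary on $L^2(\mathbb R)$. Let $H=\mathcal AL^2(0,\infty)$, with squared norm $w\int|Y|^2$. Its reproducing kernel is the claimed limit. Say that $p_n$ converges to $Y$ if $Y_{n,j}\to Y$ locally uniformly. As before, it suffices to check the hypotheses of Lemma 3.5.

We need two estimates. Recall that $|\operatorname{Ai}(\zeta)|\le C|\mathrm e^{-\frac23\zeta^{3/2}}|$ for $|\arg\zeta|\le\pi$, and that $\operatorname{Re}(\zeta+t)^{3/2}$ is non-decreasing in $t$. The Airy equation gives $\zeta\,\mathcal Aa=\mathcal A(a''-ta)$. Hence, for $a\in C_c^\infty(0,\infty)$ and all $m$,
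$$|\mathcal Aa(\zeta)|\le C_m(1+|\zeta|)^{-m}\big|\mathrm e^{-\frac23\zeta^{3/2}}\big|.\tag{4.4}$$
For $a\in C_c^\infty(-\infty,0)$, use $\operatorname{Ai}(\zeta)=-\omega^{-1}\operatorname{Ai}(\omega^{-1}\zeta)-\omega\operatorname{Ai}(\omega\zeta)$ with $\omega=\mathrm e^{2\pi i/3}$. The same argument gives $\mathcal Aa=A^++A^-$, with $A^\pm$ entire and
$$|A^\pm(\zeta)|\le C_m(1+|\zeta|)^{-m}\big|\mathrm e^{\frac23\zeta^{3/2}}\big|,\qquad\pm\operatorname{Im}\zeta\ge0.\tag{4.5}$$

Let $\|p_n\|$ be bounded. By (3.2), a subsequence of $Y_{n,j}$ converges to an entire function $Y\in L^2(\mathbb R)$ with
$$|Y(\zeta)|\le C\operatorname{dist}(\zeta,\mathbb R_-)^{-1/2}\big|\mathrm e^{-\frac23\zeta^{3/2}}\big| .$$
By (4.5) and Cauchy's theorem, $\int_{\mathbb R}YA^\pm=0$. Thus $Y$ is orthogonal to $\mathcal AL^2(-\infty,0)$, that is, $Y\in H$.

If $k\ne j$ and $\xi_0\notin J_k(x_0)$, our assumption gives $\varphi_k+\operatorname{Im}\eta_j\le-c|\operatorname{Im}z|$ near $x_0$ on at least one side of $\mathbb R$. The contour deformation of Proposition 3.3 then shows that $Y_{n,k}\to0$ weakly on bounded intervals. The remaining $\mathbf e_k(x_0)$, $k\ne j$, span the range of $\Pi(x_0,\xi_0)$. Weak lower semicontinuity gives $\liminf\|p_n\|^2\ge w\int|Y|^2$, which is hypothesis 1.

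For hypothesis 2, let $Y=\mathcal Aa$ with $a\in C_c^\infty(0,\infty)$. Write $\mathbf e_j(x_0)(I_N-\Pi(x_0,\xi_0))=\sum_kb_k\mathbf e_k(x_0)$, where $b_j=1$ and the other non-zero $b_k$ have $\xi_0\in J_k(x_0)$. For all these $k$ we have $\varphi_j\le\varphi_k$ near $x_0$, by (2.2). On the $k$th sheet put
$$\tilde f_n=b_k(\gamma n^{2/3})^{1/2}\chi(z)\,Y\big(n^{2/3}\lambda(z)\big)\,\mathrm e^{in\eta_j+nq_k/2},$$
with $\chi$ as in the previous proof. By (4.4), Lemma 3.2 applies. It gives polynomials converging to $Y$ with $\|p_n\|^2\to w\int|Y|^2$. ∎

## 5 Explicit formulas for special situations

We start with the direct analogue of a polynomial potential.

**Proposition 5.1.** *Let $Q$ be a Hermitian matrix polynomial of positive even degree with positive definite leading coefficient. Let $M$ be continuous, positive definite and of at most polynomial growth on $\mathcal I=\mathbb R$. Then* (H1) *and* (H2) *hold, and the $R_j\,dz^2$ are the branches of a meromorphic quadratic differential on $X$. In a suitable orthonormal basis the limit* (4.3) *is*
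$$K(\zeta,\zeta')=\operatorname{diag}\left(\frac{\sin\pi\rho_j(x_0)(\zeta-\zeta')}{\pi(\zeta-\zeta')}\right)_{j=1}^N .$$

*Proof.* Condition (H2) is clear. By Rellich's theorem [15, Chapter II, §6], the eigenvalues and eigenprojections of $Q(x)$ are analytic on $\mathbb R$, and those of $x^{-\deg Q}Q(x)$ are analytic at $\infty$.

Let $X'$ be the normalization of an irreducible component of the curve $\det(Q(z)-q)=0$, and let $m$ be its multiplicity. Then $X'$ is unramified over $\mathbb R\cup\{\infty\}$, and the eigenspaces form a bundle of rank $m$ on $X'$. Twist this bundle at a point with non-real projection until it is globally generated. Linear dependence of $m$ sections at a given point is a condition of real codimension two, so $m$ generic sections are independent at all points over $\mathbb R\cup\{\infty\}$. Take $m$ copies of $X'$, with one of these sections as $v$ on each, and do the same for every component. The eigenspaces over a real point, or over $\infty$, are mutually orthogonal, so (H1) holds.

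Complex conjugation acts on $X$, fixes $\Gamma$ and preserves $u$. Hence $\eta_j'=0$. The differential $(2\partial u-dq/2)^2$ is meromorphic off $S$ and, by Proposition 2.1, continues across $S$. The windows $(-\pi\rho_j,\pi\rho_j)$ are nested, so applying Gram–Schmidt to the $\mathbf e_j(x_0)$ in order of decreasing density diagonalizes all the $\Pi(x_0,\xi)$. ∎

Consider now the weight of [6]. Replace $x,\alpha,s,B$ by $nx,n\alpha,n^2s,nB$. Up to a constant congruence, it becomes
$$W_n(x)=x^{n\alpha}\mathrm e^{-n(x+s/x)}x^{nB}x^{nB^*},\qquad x>0,\quad s>0.\tag{5.1}$$
Assume $B=V\operatorname{diag}(b_j)V^{-1}$. Then (H1) and (H2) hold with $X$ a union of $N$ spheres, $M=I_N$, and
$$q_j=x+s/x-(\alpha+2b_j)\log x .$$
The $\mathbf e_j$ are the rows of $V^{-1}$, and $\rho_j$ is the scalar equilibrium density for $\operatorname{Re}q_j$. Since $x\operatorname{Re}q_j'$ is increasing, $S_j$ is a single interval [20, Theorem IV.1.10]. The frequencies are
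$$\xi_j^\pm(x)=\frac{\operatorname{Im}b_j}{x}\mp\pi\rho_j(x).$$
Let $\nu_j$ be the arcsine distribution on $S_j$, and let $\beta_n=h_{n,n}h_{n-1,n}^{-1}$ be the recursion coefficient that appears in the Toda system of [6].

**Proposition 5.2.** *Let the $b_j$ be distinct, and put $\Lambda_n=V\operatorname{diag}(\mathrm e^{-n\kappa_j})$. With the step functions $w_j^\pm$ of* (4.2),
$$\Lambda_n^{-1}h_n\Lambda_n^{-*}\to\operatorname{diag}\left(\frac{\pi|S_j|}2\exp\frac12\int\log\big(w_j^+w_j^-\big)\,d\nu_j\right),\qquad\Lambda_n^{-1}\beta_n\Lambda_n\to\operatorname{diag}\left(\frac{|S_j|^2}{16}\right).$$

*Proof.* Here $R_j$ is rational, and $R_j=\frac14-(1+\frac\alpha2+\operatorname{Re}b_j)/z+O(z^{-2})$ at infinity. It changes sign on $\mathcal I$, so it is not a square.

Suppose that frequencies of two non-empty windows $J_j$, $J_k$ coincide on an interval. Then $\operatorname{Im}(b_j-b_k)/x=\pm\sqrt{-R_j}\pm\sqrt{-R_k}$. If the left side were non-zero, $\sqrt{-R_j}$ would be rational. So it vanishes, $R_j=R_k$, and $b_j=b_k$. Thus (4.2) applies, and $\mathcal H_n$ is an orthogonal sum of $N$ scalar Hardy spaces, in which we may take $E_n=\mathrm e^{ng}$.

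Mapping the complement of $S_j$ onto a disc, Szegő's theorem shows that the minimum of $\sum_\pm\int_{S_j}|F_\pm|^2w_j^\pm dx$ under $F(\infty)=1$ is the $j$th entry of the first limit. Theorem 4.1(a) and (4.1) prove the first formula.

Passing to degree $n-1$ multiplies $w_j^\pm$ by $\mathrm e^{-\operatorname{Re}q_j}$. Since $\frac12\int\operatorname{Re}q_j\,d\nu_j=\int u\,d\nu_j=\kappa_j+\log(|S_j|/4)$, the second formula follows. ∎

The kernel $K_n$ defines a determinantal process on $\mathcal I\times\{1,\dots,N\}$. Forgetting the labels gives a point process on $\mathcal I$ which does not depend on the factorization $W_n=T_nT_n^*$. Its two-point cluster function is $\operatorname{tr}K_n(x,x')K_n(x',x)$. The last result shows that non-commutativity is visible in the limit of this process.

**Proposition 5.3.** *In* (5.1) *take*
$$B=\begin{pmatrix}0&1\\-b^2&0\end{pmatrix},\qquad b>0,\quad b\ne1 .$$
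*At every $x_0$ with $\rho_1(x_0)>0$, the projections $\Pi(x_0,\xi)$ do not all commute. The limiting two-point cluster function is not that of any superposition of independent sine processes.*

*Proof.* The eigenvalues of $B$ are $\pm ib$. Hence $\rho_1=\rho_2=\rho$, the windows are $\pm b/x_0+(-\pi\rho,\pi\rho)$, and the $\mathbf e_j$ are proportional to $(\pm ib,1)$. Near the two extreme frequencies, $\Pi$ equals the rank one projections $\Pi_1$ and $\Pi_2$ onto these rows. They satisfy
$$\operatorname{tr}\Pi_1\Pi_2=\left(\frac{1-b^2}{1+b^2}\right)^2\in(0,1),$$
so they do not commute.

By Theorem 4.3 the limiting cluster function is $\operatorname{tr}K(\zeta,\zeta')K(\zeta',\zeta)$. Its Fourier transform in $\zeta'-\zeta$ is
$$\frac1{2\pi}\int\operatorname{tr}\Pi(x_0,\xi)\,\Pi(x_0,\xi+\tau)\,d\xi .$$
For $\tau$ slightly smaller than $2b/x_0+2\pi\rho$, this is linear in $\tau$ with slope $-\operatorname{tr}\Pi_1\Pi_2/2\pi$. For independent sine processes of densities $d_i$, the transform is $\sum_i(d_i-|\tau|/2\pi)_+$, whose slopes are integer multiples of $1/2\pi$. ∎
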